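\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\bG}{\mathbf G}
\newcommand{\wick}[1]{\,{:}#1{:}\,}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

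\title[Condensation in the trapped $\Phi^4_3$ model]{On the $\Phi^4_3$ model for the harmonic oscillator: Bose--Einstein condensation down to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\Phi^4_3$ model with harmonic confinement, which is the formal equilibrium of the three-dimensional stochastic Gross--Pitaevskii equation, undergoes Bose--Einstein condensation in the thermodynamic limit, and we identify the threshold. At every coupling, the one-particle density matrix in a trap of frequency $\om\to0$ has norm of order $\om^{-3}$ if the chemical potential exceeds the critical value of the homogeneous model, and norm $O(\om^{-2})$ otherwise. This holds for real and complex fields, and for anisotropic traps.

The proof rests on an infrared bound for angular modes, which needs no translation invariance. This bound is a continuum phenomenon. We therefore also show, by correlation inequalities, that the lattice two-point functions converge to a rotation covariant limit at every coupling.
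\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

A trapped Bose gas at positive temperature is commonly described by the stochastic Gross--Pitaevskii equation \cite{BBDBG,GD}
\begin{equation}\label{sgpe}
\partial_t\psi+(i+\gamma_0)\big(H_\om\psi-\mu\psi+\la|\psi|^2\psi-\infty\cdot\psi\big)=\sqrt{2\gamma_0}\,\xi,\qquad H_\om:=-\Delta_{\R^3}+\om^2|x|^2 .
\end{equation}
Here $\xi$ is a space-time white noise, $\gamma_0>0$ is a damping rate, $\la>0$ is the coupling and $\mu\in\R$ is the chemical potential. The formal equilibrium of \eqref{sgpe} is the $\Phi^4_3$ measure
\begin{equation}\label{formal}
Z^{-1}\exp\Big(-\int_{\R^3}\tfrac12|\nabla\psi|^2+\tfrac12\big(\om^2|x|^2-\mu-\infty\big)|\psi|^2+\tfrac\la4|\psi|^4\Big)\,d\psi .
\end{equation}
Deya, Fukuizumi and Thomann gave a meaning to the real, purely dissipative version of \eqref{sgpe} in \cite{DFT1}. In \cite{DFT2} they obtained global solutions and an invariant measure, which they showed to be unique when the confinement is strong. Mackowiak and Minguella \cite{MM} solved the complex equation locally in time, with constant counterterms.

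These works leave aside the phenomenon for which the model was devised: \emph{does the equilibrium contain a condensate?} The question arises in the thermodynamic limit $\om\to0$, with $\la$ and $\mu$ fixed, in which the cloud has volume of order $\om^{-3}$. Following Penrose and Onsager \cite{PO}, there is condensation when the operator with kernel $\av{\psi(x)\overline{\psi(y)}}$ has norm of the order of this volume.

\smallskip

The closest results known to us are the following:

\noindent
$\bullet$ the phase transition of the translation invariant $\Phi^4_3$ model, proved by Fr\"ohlich, Simon and Spencer \cite{FSS} through the infrared bound, and the study of the real model on large tori at low temperature in \cite{CGW};

\noindent
$\bullet$ continuous symmetry breaking without reflection positivity, for lattice spins at low temperature \cite{FS,KK,Bal,GS};

\noindent
$\bullet$ order in large finite domains throughout the ordered phase, for lattice models with a discrete symmetry \cite{Bod,GPPS};

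\noindent
$\bullet$ condensation of trapped quantum gases in the Gross--Pitaevskii scaling \cite{LS,DSY}, and of the homogeneous dilute hard-sphere gas at sufficiently low positive temperature \cite{OAI};

\noindent
$\bullet$ the derivation from quantum gases of the complex $\Phi^4_3$ measure on the torus \cite{NZZ}, and of the trapped $\Phi^4_2$ measure \cite{CKRT}.

\smallskip

None of these methods appears to apply to \eqref{formal}. The trap destroys the translation invariance used in \cite{FSS}. Moreover, a continuum field is a limit of lattice models close to their critical point, so that it is not in a low temperature regime at the lattice scale. We prove here that condensation does occur, and that it starts exactly at the critical point of the homogeneous model.

\medskip

Fix $\la>0$ and $N\in\{1,2\}$. The field $\phi$ takes values in $\R^N$. The case $N=1$ is the real model, and $N=2$ is the complex one, with $\psi=\phi^1+i\phi^2$. We call \emph{trap} a locally Lipschitz function $V:\R^3\to\R$ such that $V\to+\infty$ at infinity and $V\le C(1+|x|^2)$. For $\eps=2^{-n}$, write $\int_\eps=\eps^3\sum_{x\in\eps\Z^3}$, let $C_\eps$ be the kernel of $(1-\Delta_\eps)^{-1}$, and introduce the usual counterterm \cite{BFS83b}
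\[
a_\eps:=-(N+2)\la\,C_\eps(0)+2(N+2)\la^2\int_\eps C_\eps^3 .
\]
On fields $\phi:\eps\Z^3\to\R^N$ which vanish outside a finite box $\Lambda$, consider the Gibbs measure with energy
\begin{equation}\label{energy}
\int_\eps\ \tfrac12|\nabla_\eps\phi|^2+\tfrac12(V+a_\eps)|\phi|^2+\tfrac\la4|\phi|^4 .
\end{equation}
As $\Lambda\uparrow\eps\Z^3$, the two-point function $\av{\phi^1(x)\phi^1(y)}$ increases to a limit $G^\eps_V(x,y)$. We identify kernels, operators and bilinear forms. Finally, for a bounded set $\Omega$, let
\begin{equation}\label{flat}
V_{\mu,\Omega}(x):=-\mu+\dist(x,\Omega)^2 .
\end{equation}
Our first statement defines the model and its critical point.

\begin{theorem}\label{theo:model}
$(i)$ For every trap $V$ there is a bounded operator $G_V\ge0$ on $L^2(\R^3)$ such that $G_V^\eps(f,f')\to G_V(f,f')$ for all $f,f'\in C_c(\R^3)$. The map $V\mapsto G_V$ is covariant under all isometries of $\R^3$.

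\noindent
$(ii)$ For every $\mu\in\R$, the limit $\cG_\mu:=\lim_{R\to\infty}G_{V_{\mu,B(0,R)}}$ exists as a form on $C_c(\R^3)$ and is Euclidean invariant. There is a unique number $\rho(\mu)\ge0$ such that
\begin{equation}\label{hom}
0\le \cG_\mu(f,f)-\rho(\mu)\Big(\int f\Big)^2\le \av{f,(-\Delta)^{-1}f}\quad\text{for all }f .
\end{equation}

\noindent
$(iii)$ The function $\rho$ is nondecreasing and left-continuous, and $\rho(\mu)\ge c\mu$ for large $\mu$, with $c>0$. There is $\mu_c\in\R$ such that $\rho(\mu)>0$ if and only if $\mu>\mu_c$.
\end{theorem}

Thus $\rho(\mu)$ is the condensate density, per component, of the homogeneous gas. Our main result reads as follows. The harmonic oscillator corresponds to $U(y)=|y|^2$.

\begin{theorem}\label{theo:main}
Let $U\ge0$ be a trap with $U(0)=0$, let $\mu\in\R$, and let $G^{(\om)}$ be the operator $G_V$ associated with $V(x)=U(\om x)-\mu$. The following assertions hold as $\om\to0$.

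\noindent
$(i)$ If $\mu\le\mu_c$, then $\|G^{(\om)}\|=O(\om^{-2})$.

\noindent
$(ii)$ If $\mu>\mu_c$, then $c\,\om^{-3}\le\|G^{(\om)}\|\le C\om^{-3}$ for some $c,C>0$.

\noindent
$(iii)$ Let $\mu'<\mu$, and let $u,v$ be continuous probability densities with compact support in the same connected component of $\{U<\mu-\mu'\}$. With $u_\om:=\om^3u(\om\,\cdot)$ and $v_\om:=\om^3v(\om\,\cdot)$,
\[
\rho(\mu')\le\liminf_{\om\to0}G^{(\om)}(u_\om,v_\om)\le\limsup_{\om\to0}G^{(\om)}(u_\om,v_\om)\le\rho(\mu).
\]
\end{theorem}

\begin{remark}
For a harmonic trap, isotropic or not, item $(iii)$ gives long-range order across the whole ellipsoid $\{\mu-U>\mu_c\}$. Since $\rho$ is left-continuous, the two bounds merge near the centre, where the condensate density is exactly $\rho(\mu)$. The definition of $\rho$ only concerns distances which stay bounded while the volume diverges. The point of the theorem is that this order survives at distances comparable to the size of the system.
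\end{remark}

\begin{remark}
By dilation, small $\om$ corresponds to the operator $-\Delta+|x|^2$ with the large coupling $\la\om^{-1/2}$. This is the regime opposite to the strong confinement regime of \cite{DFT2}.
\end{remark}

\begin{remark}
Let us say what is not proved. Away from the centre, one expects the exact condensate profile $\rho(\mu-U)^{1/2}$, and we only obtain the bounds in $(iii)$. The value $\mu_c$ is defined through the monotone limit $\cG_\mu$, and we do not compare it with its periodic analogue. Finally, we work with the two-point function of the equilibrium measure and with constant counterterms. We do not identify this measure with the invariant measures of \cite{DFT2}, whose counterterms depend on $x$.
\end{remark}

\subsection{Basis of the proof}

A radial potential is symmetric with respect to every plane through its centre. We show that reflection positivity in all these planes controls the angular fluctuations of the field, however deep the potential is.

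\begin{theorem}[Angular infrared bound]\label{theo:ang}
Let $V$ be a trap and $F\in C_c^\infty(\R^3)$.

\noindent
$(i)$ Assume that $V$ is invariant under the rotations about an axis. If $\vt$ is the angle about this axis and $r_\perp$ the distance to it, then
\[
G_V(\partial_\vt F,\partial_\vt F)\le\|r_\perp F\|_2^2 .
\]

\noindent
$(ii)$ Assume that $V$ is radial and that $F$ has mean zero on every sphere centred at $0$. If $F_l$ is the component of $F$ on the spherical harmonics of degree $l$, then
\[
G_V(F,F)\le\sum_{l\ge1}\frac{2}{l(l+1)}\,\big\||x|F_l\big\|_2^2 .
\]
\end{theorem}

Item $(ii)$ is a two-dimensional infrared bound on each sphere. It shows that the averages of the field over two balls of radius $s$, centred on the same sphere of radius $r\gg s$, differ by $O(s^{-1}\log r)$ in mean square. Order at scale $s$ thus spreads along the sphere to much larger distances.

Now two nearby points of the cloud always lie on a sphere contained in the cloud. By Ginibre's inequality, we may replace the trap by a larger potential which is radial about the centre of that sphere. Order at scale $s$ therefore implies order at scale $s^2$ in all directions, with a loss $O(s^{-1}\log s)$. These losses are summable, and the iteration reaches the size of the system. The argument needs no small parameter, which is why it works down to $\mu_c$.

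\subsection{Main difficulties}

Two issues have to be dealt with.

\noindent
$(i)$ Correlation inequalities come from the lattice, whereas a lattice has only finitely many planes of symmetry through a point. We need both, and hence the rotation covariance of the lattice limit. For the real field, results of this kind are known through cluster expansions \cite{FO,Park} or stochastic quantization \cite{HM,DHYZ}. We know of no statement covering two components in a trap, and so we give a direct proof. It combines correlation inequalities with Schwinger--Dyson equations, as does the construction of Brydges, Fr\"ohlich and Sokal \cite{BFS83b}. That work treats weak coupling and subsequential limits, and leaves rotation invariance open. Here we differentiate along a path which joins two different lattices.

\noindent
$(ii)$ The derivation of an infrared bound from a spectral representation goes back to \cite{FSS}, and reflection positivity on a circle was studied by Klein and Landau \cite{KL}. Such a representation only compares each angular mode with the higher ones. We fix the behaviour at high angular momentum by an entropy argument.

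\subsection{Outline of the paper}

\noindent
$\bullet$ Section \ref{sec:setting} collects the lattice inequalities, and states in Proposition \ref{prop:G} all the properties of $G_V$ that we need.

\noindent
$\bullet$ Taking this proposition for granted, we prove the angular bound in Section \ref{sec:ang}, and Theorems \ref{theo:model} and \ref{theo:main} in Section \ref{sec:cond}.

\noindent
$\bullet$ Sections \ref{sec:comp} and \ref{sec:limit} contain the proof of Proposition \ref{prop:G}.

\noindent
$\bullet$ Appendix \ref{app} derives the consequences of the random walk representation used along the way.

\section{Setting and technical tools}\label{sec:setting}

Unless otherwise stated, the constants implicit in $\lesssim$ depend only on $N$ and $\la$.

\subsection{Correlation inequalities}

We call \emph{ferromagnet} a Gibbs measure $\av{\cdot}_J$ on a finite set, with energy
\begin{equation}\label{ferro}
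\tfrac12\sum_{x,y}A_{xy}\,\phi_x\cdot\phi_y+\sum_x\Big(\frac{g_x}4|\phi_x|^4+\frac{w_x}2|\phi_x|^2-J_x\phi^1_x\Big).
\end{equation}
Here $A$ is positive definite with $A_{xy}\le0$ for $x\ne y$, $g_x\ge0$, $J_x\ge0$, and $w_x\ge0$ whenever $g_x=0$. Set
\[
G(x,y):=\av{\phi^1_x\phi^1_y}_0,\qquad m_x:=\av{\phi^1_x}_J .
\]
A \emph{positive monomial} is a product of factors $\phi_x\cdot\phi_y$ and $\phi^1_x$. By Ginibre's inequalities \cite{Gin}, which hold for $N\le2$, positive monomials have nonnegative expectations and covariances. Their expectations are thus nondecreasing in $J_x$, $-w_x$ and $-A_{xy}$.

The next lemma is a variant of the Gaussian inequalities of \cite{BFS82,BFS83a}, and is proved in Appendix \ref{app}. Inequalities between kernels are meant pointwise.

\begin{lemma}\label{lem:rw}
$(i)$ There is a kernel $K_J\ge0$, nonincreasing in $J$, such that $K_0=G$, $m=K_JJ$ and
\[
\av{\phi_x\cdot\phi_y}_J\le NK_J(x,y)+m_xm_y .
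\]
If $w\ge0$, then $K_J\le(A+w)^{-1}$.

\noindent
$(ii)$ Let $P$ be a positive monomial of degree $n$, with sites $x_1,\dots,x_n$. For $I\subset\{1,\dots,n\}$, let $G_I$ be the sum, over the pairings of $I$, of the products of the $G(x_i,x_{i'})$. Then $\av P_0\le C_nG_{\{1,\dots,n\}}$, and
\[
0\le\av P_J-\av P_0\le C_n\sum_{I\ne\emptyset}G_{I^c}\prod_{i\in I}m_{x_i}.
\]

\noindent
$(iii)$ Let $G'$ correspond to $w+W$, with $W\ge0$. Then $G'\le G\le G'+G'WG$.
\end{lemma}

Taking $J=tf$ in $(ii)$ and letting $t\to0$, we get for $f\ge0$
\begin{equation}\label{leb}
0\le\mathrm{Cov}_0\Big(\phi_x\cdot\phi_y,\big(\textstyle\sum_uf_u\phi^1_u\big)^2\Big)\lesssim(Gf)_x(Gf)_y .
\end{equation}
Item $(iii)$ gives, again for $f\ge0$,
\begin{equation}\label{lip}
0\le G(f,f)-G'(f,f)\le\sum_xW_x(Gf)_x^2 .
\end{equation}

We also use three classical facts about the nearest neighbour model \eqref{energy}. First, it is reflection positive with respect to a coordinate plane, if $V$ and $\Lambda$ are symmetric. Secondly, for constant $V$ on a cubic torus with an even number of sites per side, Gaussian domination \cite{FSS} states that for every vector field $F$,
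\begin{equation}\label{gd}
\Big\langle\exp\int_\eps\nabla_\eps\phi^1\cdot F\Big\rangle\le\exp\Big(\frac12\int_\eps|F|^2\Big).
\end{equation}
Thirdly, for constant $V$, the inequalities of Messager and Miracle-Sol\'e \cite{MMS} give
\begin{equation}\label{mms}
G^\eps_V(0,x)\le G^\eps_V(0,y)\quad\text{whenever }|y|_1\le|x|_\infty .
\end{equation}
Their proof for our weight and $N=2$ is recalled in Appendix \ref{app}.

\subsection{The continuum two-point function}

Let $M_0\ge1$ be the constant given by Lemma \ref{lem:unif} below. A Lipschitz potential $V$ is \emph{admissible}, with parameters $(M,B)$, if $M\ge M_0$, $|V|\le M$, and $V=M$ outside the ball $B$. If $V$ is a trap, then $V\wedge M$ is admissible for large $M$.

\begin{proposition}\label{prop:G}
Let $V$ be a trap or an admissible potential. Then $G^\eps_V$ converges, as a form on $C_c(\R^3)$, to a bounded operator $G_V\ge0$ on $L^2(\R^3)$ with the following properties.

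\smallskip\noindent
\textup{(P1)} If $V\le V'$ and $f,f'\ge0$, then $0\le G_{V'}(f,f')\le G_V(f,f')$. If $V$ is a trap, then $G_{V-\mu}(f,f')$ is continuous in $\mu$.

\smallskip\noindent
\textup{(P2)} For every isometry $\theta$, one has $G_{V\circ\theta}(f\circ\theta,f\circ\theta)=G_V(f,f)$. If $\theta$ is a reflection which preserves $V$, and $f$ is supported on one side of its plane, then $G_V(f,f\circ\theta)\ge0$.

\smallskip\noindent
\textup{(P3)} If $V\ge-M$, then $G_V(f,f)\le C_M(\|f\|_1^2+\|f\|_2^2)$. If $V$ is admissible with parameters $(M,B)$, then $\|G_V\|\lesssim1+\|\1_BG_V\1_B\|$.

\smallskip\noindent
\textup{(P4)} Let $V_1$ be admissible and $0\le f\in C_c(\R^3)$. There is $C=C(V_1,f)$ with the following property. If $V_1\le V\le V'$, $V'=V$ on $B(0,R)$, $R\ge C$ and $V'-V\le D|x|^2$, then
\[
G_V(f,f)-G_{V'}(f,f)\le CD/R .
\]
In particular, $G_{V\wedge M}\to G_V$ weakly as $M\to\infty$, for every trap $V$.

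\smallskip\noindent
\textup{(P5)} If $V$ is admissible, there is $\mathcal E_V<\infty$ such that, for all $0<t<1$ and all smooth compactly supported vector fields $F_1,\dots,F_n$ which are orthonormal in $L^2$,
\[
\sum_{i=1}^nG_V(\dv F_i,\dv F_i)\le\frac1t\Big(n\log\frac1{1-t}+2\mathcal E_V\Big).
\]

\smallskip\noindent
\textup{(P6)} For every large $M$, there are an admissible $V\ge-M$ and a function $0\le f\le1$, supported in $B(0,40M^{-1/2})$, such that $G_V(f,f)\gtrsim M^{-2}$.
\end{proposition}

This contains Theorem \ref{theo:model} $(i)$. The proof is given in Sections \ref{sec:comp} and \ref{sec:limit}, which do not depend on Sections \ref{sec:ang} and \ref{sec:cond}.

\section{The angular infrared bound}\label{sec:ang}

\subsection{Proof of Theorem \ref{theo:ang}}

$(i)$ By (P4) we may assume that $V$ is admissible. Use cylindrical coordinates $(r_\perp,\vt,z)$ about the axis. Then $V$ is a function of $(r_\perp,z)$, so it is symmetric with respect to every plane containing the axis.

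Fix a nonzero real function $f(r_\perp,z)$, smooth and compactly supported away from the axis. The form $u\mapsto G_V(fu,fu)$ on $L^2(\R/2\pi\Z)$ is bounded, nonnegative, and invariant under rotations and reflections by (P2). Hence there are numbers $c_n=c_{-n}\ge0$ such that
\[
G_V(fu,fu)=\sum_{n\in\Z}c_n|u_n|^2\qquad\text{for }u(\vt)=\sum_nu_ne^{in\vt}.
\]

\emph{High frequencies.} Let $e_\vt$ be the angular unit vector. For $n\ge1$, the vector fields
\[
F_n:=\sqrt2\,\|r_\perp f\|_2^{-1}\,r_\perp f\cos(n\vt)\,e_\vt
\]
are orthonormal, and $G_V(\dv F_n,\dv F_n)=n^2c_n\|r_\perp f\|_2^{-2}$. Applying (P5) to a single field shows that $\sup_nn^2c_n<\infty$. Now apply it to $F_1,\dots,F_n$, divide by $n$, and let $n\to\infty$ and then $t\to0$. This gives
\begin{equation}\label{high}
\liminf_{n\to\infty}n^2c_n\le\|r_\perp f\|_2^2 .
\end{equation}

\emph{Monotonicity.} The function $c(\vt):=\sum_nc_ne^{in\vt}$ is continuous. By reflection positivity in the plane $\{\vt\in\pi\Z\}$, the kernel $c(\vt+\vt')$ is positive semidefinite on $(0,\pi)$. Widder's theorem \cite[Ch.~VI, \S21]{Wid} states that a continuous function with this property is, on $(0,2\pi)$, the two-sided Laplace transform of a positive measure. Since $c(2\pi-\vt)=c(\vt)$, there is a positive measure $\sigma$ such that
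\[
c(\vt)=\int_{[0,\infty)}\cosh\big(a(\vt-\pi)\big)\,\sigma(da),\qquad0<\vt<2\pi .
\]
As $c$ is integrable, Fubini's theorem yields for $n\ge1$
\[
n^2c_n=\frac1\pi\int_{[0,\infty)}\frac{n^2}{n^2+a^2}\,a\sinh(\pi a)\,\sigma(da).
\]
This is nondecreasing in $n$. By \eqref{high}, we get $n^2c_n\le\|r_\perp f\|_2^2$ \emph{for every} $n\ge1$.

Since $G_V$ is bounded, this inequality extends to all bounded, compactly supported $f$. Finally, expand $F$ in the functions $\cos n\vt$ and $\sin n\vt$, with coefficients depending on $(r_\perp,z)$. By (P2), the terms are orthogonal for $G_V$. Summing their contributions proves $(i)$.

\smallskip

$(ii)$ Let $\Omega_1,\Omega_2,\Omega_3$ be the generators of the rotations about the coordinate axes. By (P2), $G_V$ commutes with rotations. Therefore the $F_l$ are orthogonal for $G_V$, and
\[
l(l+1)\,G_V(F_l,F_l)=\sum_{i=1}^3G_V(\Omega_iF_l,\Omega_iF_l)\le2\big\||x|F_l\big\|_2^2 .
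\]
We used $(i)$, and the fact that the squared distances to the three axes add up to $2|x|^2$. \qed

\subsection{Two local averages on a sphere}

For $s\ge1$, call \emph{bump of size $s$} a radial probability density $f$, supported in $B(0,2s)$, with $f\le s^{-3}$. We write $f_x:=f(\cdot-x)$.

\begin{lemma}\label{lem:bump}
Let $V$ be a trap which is radial about a point $z$, and let $|x-z|=|y-z|=r$. For every bump $f$ of size $s$,
\[
G_V(f_x-f_y,f_x-f_y)\lesssim s^{-1}\log(2+r/s).
\]
\end{lemma}

\begin{proof}
We may take $z=0$. The function $F=f_x-f_y$ has mean zero on every sphere centred at $0$, and Theorem \ref{theo:ang} $(ii)$ applies to it by density. If $r\le4s$, it gives the bound $\||x|F\|_2^2\lesssim s^{-1}$.

Assume that $r>4s$. Then $F$ is supported in the shell $\big||x|-r\big|\le2s$. For $\varrho$ in this range, the function $w=F(\varrho\,\cdot)$ on the unit sphere is bounded by $s^{-3}$, and its support has area $O(s^2r^{-2})$. Its components satisfy $\|w_l\|_2^2\le\frac{2l+1}{4\pi}\|w\|_1^2$. Splitting the sum at $l=r/s$, we get
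\[
\sum_{l\ge1}\frac{\|w_l\|_2^2}{l(l+1)}\lesssim\|w\|_1^2\log(r/s)+\frac{s^2}{r^2}\|w\|_2^2\lesssim s^{-2}r^{-4}\log(r/s).
\]
It remains to multiply by $\varrho^4$ and to integrate in $\varrho$.
\end{proof}

\section{Condensation}\label{sec:cond}

We write $G_{\mu,\Omega}$ for the two-point function of the potential \eqref{flat}, and $\eta_s$ for the uniform probability density on $B(0,s)$. By (P1), $G_{\mu,\Omega}$ increases with $\mu$ and $\Omega$ on nonnegative functions.

\subsection{The homogeneous model}

\begin{proof}[Proof of Theorem \ref{theo:model} $(ii)$--$(iii)$]
By (P1) and (P3), the limit $\cG_\mu$ exists on all compactly supported $L^2$ functions. Since $B(0,R-|z|)\subset B(z,R)\subset B(0,R+|z|)$, it does not depend on the centre of the balls. It is thus Euclidean invariant by (P2).

We claim that, for every trap or admissible potential $V\ge-\mu$,
\begin{equation}\label{dom}
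G_V(f,f')\le\cG_\mu(f,f')\qquad\text{for }f,f'\ge0 .
\end{equation}
By (P1), it suffices to consider admissible $V$. The trap $V'=\max(V,V_{\mu,B(0,R)})$ equals $V$ on $B(0,R)$, and $V'-V\le|x|^2$. By (P4), $G_{V'}\to G_V$ as $R\to\infty$. Since $G_{V'}\le G_{\mu,B(0,R)}$ on nonnegative functions, \eqref{dom} follows.

By the Bochner--Schwartz theorem, $\cG_\mu(f,f)=\int|\hat f|^2d\sigma$ for a positive measure $\sigma$. The form $\cG_\mu$ inherits Theorem \ref{theo:ang} $(i)$ for every axis. Send the axis to infinity and divide by the square of its distance to the origin. We obtain $\cG_\mu(\partial_ef,\partial_ef)\le\|f\|_2^2$ for every unit vector $e$. Hence, away from $k=0$, the measure $\sigma$ has a density bounded by $(2\pi)^{-3}|k|^{-2}$. This is \eqref{hom}, with $\rho(\mu)=\sigma(\{0\})$. In particular, for every bump $f$ of size $s$, such as $\eta_s$,
\begin{equation}\label{bumphom}
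\rho(\mu)\le\cG_\mu(f,f)\le\rho(\mu)+C/s,
\end{equation}
where $C$ is universal. This also shows that $\rho(\mu)$ is unique.

The function $\mu\mapsto\cG_\mu(\eta_s,\eta_s)$ is a supremum of continuous nondecreasing functions. It is thus nondecreasing and left-continuous, and so is its uniform limit $\rho$. If $\mu\le-M_0$, then $\cG_\mu$ is dominated by the bounded operator associated with $V\equiv M_0$, whence $\rho(\mu)=0$. On the other hand, (P6), \eqref{dom} and \eqref{hom} give, for large $M$,
\[
M^{-2}\lesssim\cG_M(f,f)\lesssim\rho(M)M^{-3}+M^{-5/2}.
\]
Thus $\rho(M)\gtrsim M$. The number $\mu_c:=\sup\{\mu:\rho(\mu)=0\}$ is therefore finite, and $\rho(\mu_c)=0$ by left-continuity.
\end{proof}

\subsection{Propagation of order through the scales}

Fix $\mu$, and set
\[
\alpha(f,R):=G_{\mu,B(0,R)}(f,f).
\]

\begin{lemma}\label{lem:step}
Let $f$ be a bump of size $s$. If $\Omega$ contains the ball with centre $\frac{x+y}2$ and radius $R+\frac{|x-y|}2$, then
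\[
G_{\mu,\Omega}(f_x,f_y)\ge\alpha(f,R)-Cs^{-1}\log\big(2+|x-y|/s\big).
\]
\end{lemma}

\begin{proof}
By (P1), we may assume that $\Omega$ is this ball. Write $G=G_{\mu,\Omega}$. By symmetry, $G(f_x,f_x)=G(f_y,f_y)$, so that
\[
G(f_x,f_y)=G(f_x,f_x)-\tfrac12G(f_x-f_y,f_x-f_y).
\]
The first term is at least $\alpha(f,R)$, since $B(x,R)\subset\Omega$. The second one is estimated by Lemma \ref{lem:bump}.
\end{proof}

\begin{lemma}\label{lem:iter}
Let $\delta>0$. For every large $L$, there are $s\in(L^{1/4},L^{1/2}]$, a bump $f$ of size $s$, and $R\le5L^{1/2}$, such that $\alpha(f,R)\ge\rho(\mu)-2\delta$.
\end{lemma}

\begin{proof}
Let $s_0\ge2$ be large and $f^{(0)}:=\eta_{s_0}$. By \eqref{bumphom}, there is $R_0$ such that $\alpha(f^{(0)},R_0)\ge\rho(\mu)-\delta$. Define
\[
s_{j+1}:=s_j^2,\qquad f^{(j+1)}:=f^{(j)}*\eta_{s_{j+1}},\qquad R_{j+1}:=R_j+2s_{j+1}.
\]
Then $f^{(j)}$ is a bump of size $s_j$, and $R_j\le R_0+4s_j$. Lemma \ref{lem:step} applies to $f^{(j)}$, $R=R_j$, $\Omega=B(0,R_{j+1})$ and all $x,y\in B(0,s_{j+1})$. Averaging over $x$ and $y$, we get
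\[
\alpha(f^{(j+1)},R_{j+1})\ge\alpha(f^{(j)},R_j)-Cs_j^{-1}\log s_j .
\]
The constant $C$ does not depend on $R_0$. We may thus have chosen $s_0$ so large that the losses add up to less than $\delta$. It remains to pick $j$ such that $s_j\le L^{1/2}<s_{j+1}$.
\end{proof}

We can now determine the limit exactly in a trap with a flat bottom.

\begin{proposition}\label{prop:flat}
Let $\Omega$ be a bounded connected open set, and let $u,v\in C_c(\Omega)$ be probability densities. Then
\[
\lim_{\om\to0}G_{\mu,\Omega/\om}(u_\om,v_\om)=\rho(\mu).
\]
\end{proposition}

\begin{proof}
Write $L=1/\om$, $G=G_{\mu,L\Omega}$ and $\rho=\rho(\mu)$. Let $D$ be the union of the supports of $u$ and $v$. There are $r>0$ and $n\ge1$ such that any two points of $D$ are joined by a chain of at most $n$ steps of length at most $r$, whose points are at distance at least $2r$ from $\Omega^c$.

Fix $\delta>0$, and take $s,f,R$ from Lemma \ref{lem:iter}. Let $x,y$ be equal or consecutive points of such a chain, dilated by $L$. For large $L$, Lemma \ref{lem:step} applies and gives
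\[
G(f_x,f_y)\ge\rho-2\delta-O(L^{-1/4}\log L).
\]
By \eqref{dom} and \eqref{bumphom}, we also have $G(f_x,f_x)\le\rho+O(L^{-1/4})$ for every $x$. Therefore $G(f_x-f_y,f_x-f_y)\le4\delta+o(1)$. By the triangle inequality, this quantity is at most $4n^2\delta+o(1)$ for all $x,y\in LD$. Consequently, uniformly in $x,y\in LD$,
\[
\rho-2(1+n^2)\delta-o(1)\le G(f_x,f_y)\le\rho+o(1).
\]
Integrating against $u_\om(x)v_\om(y)$ gives the same bounds for $G(u_\om*f,v_\om*f)$. Since $s/L\to0$, the function $u_\om*f-u_\om$ tends to zero in $L^1\cap L^2$, and likewise for $v$. By (P3), we may remove the convolutions. As $\delta$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}

Set $V(x)=U(\om x)-\mu$, with $\om\le1$.

The upper bound in $(iii)$ follows from \eqref{dom} and \eqref{hom}. For the lower bound, choose a connected open set $\Omega$ which contains the supports of $u$ and $v$, and is relatively compact in $\{U<\mu-\mu'\}$. The function $U-\mu+\mu'$ is negative near $\overline\Omega$ and grows at most quadratically. It is thus bounded by $C\dist(\cdot,\Omega)^2$. For small $\om$, we get
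\[
V(x)\le-\mu'+C\om^2\dist(x,\Omega/\om)^2\le V_{\mu',\Omega/\om}(x).
\]
We conclude by (P1) and Proposition \ref{prop:flat}.

If $\mu>\mu_c$, apply $(iii)$ with $\mu'\in(\mu_c,\mu)$ and $u=v$ supported near $0$. Since $\|u_\om\|_2^2=\om^3\|u\|_2^2$, we obtain $\|G^{(\om)}\|\ge c\,\om^{-3}$.

Finally, let $M=\max(M_0,|\mu|)$. The potential $V\wedge M$ is admissible, with a ball $B$ of radius $O(\om^{-1})$. The norms below can be tested on nonnegative functions. By (P1), (P3), \eqref{dom} and \eqref{hom},
\[
\|G^{(\om)}\|\le\|G_{V\wedge M}\|\lesssim1+\rho(\mu)|B|+\|\1_B(-\Delta)^{-1}\1_B\|\le C\big(\rho(\mu)\om^{-3}+\om^{-2}\big).
\]
This proves $(i)$ and completes the proof of $(ii)$. \qed

\section{Comparison of two lattices}\label{sec:comp}

We now turn to Proposition \ref{prop:G}. Fix an integer $q\ge2$ and an orthogonal matrix $O$ such that $qO$ has integer entries. Then $\Gamma:=qO\Z^3$ is a sublattice of $\Z^3$, of index $q^3$. We shall join the model on $\eps\Z^3$ to the model on $\eps\Gamma$ by a path of ferromagnets. In this section, the implicit constants may depend on $q$ and on the constant $K$ in \eqref{hyp}.

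\subsection{The interpolating path}

We work on a torus $\R^3/\Pi$, where $\Pi\subset\eps\Gamma$ is a lattice of periods. We call the torus \emph{large} when its shortest period is large. We also add to the energy the term $-\int_\eps h\phi^1$, with $h\ge0$.

It is convenient to use lattice units. The sites are $x\in\T:=\Z^3/\eps^{-1}\Pi$, and
\[
\phi_x=\eps^{1/2}\phi(\eps x),\qquad g=\la\eps,\qquad v_x=\eps^2\big(V(\eps x)-1\big),\qquad j_x=\eps^{5/2}h(\eps x).
\]
Let $A$ be a convolution kernel on $\Z^3$ with inverse $\cC$, and let $\gamma\ge0$ be a $\Gamma$-periodic weight of mean one. A bar denotes the average over the sites. Consider the energy $\frac12(\phi,A\phi)+\cU_j$, where
\begin{gather*}
\cU_j:=\sum_x\gamma_x\Big[\frac g4\wick{|\phi_x|^4}+\frac12(bg^2+v_x)|\phi_x|^2-j_x\phi^1_x\Big],\qquad
b:=2(N+2)\,\overline{\gamma\,(\cC^3*\gamma)} .
\end{gather*}
Wick products are taken with respect to $\cC$, and $\cC^3$ is the pointwise cube. For $A=-\Delta+\eps^2$ and $\gamma=1$, this is \eqref{energy} up to a constant. The path has two stages, each parametrized by $s\in[0,1]$. A dot denotes $\partial_s$.

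\smallskip

\emph{Stage 1.} Take $A=-\Delta+\eps^2$ and $\gamma=1+s(q^3\1_\Gamma-1)$.

At $s=1$, the variables outside $\Gamma$ are Gaussian. Integrate them out and set $\phi'_x:=q^{1/2}\phi_{qOx}$. A direct substitution shows that we obtain a model of the same form, with weight $\gamma=1$, spacing $\eps'=q\eps$, data $(V\circ O,h\circ O)$, periods $O^{-1}\Pi$ and covariance $\cC'(x)=q\,\cC(qOx)$. In particular, the two values of $b$ agree.

The kernel $A'=\cC'^{-1}$ is, up to a factor, a Schur complement of $A$. Its off-diagonal entries are therefore nonpositive. By Poisson summation, on $[-\pi,\pi]^3$,
\[
\hat A'=\frac{\alpha}{1+r\alpha},\qquad\alpha(k):=q^2\hat A(Ok/q)=\eps'^2+|k|^2+O(|k|^4),
\]
where $r\ge0$ is smooth, uniformly in $\eps$.

\smallskip

\emph{Stage 2.} Take $\gamma=1$ and $A=(1-s)A'+s(-\Delta+\eps'^2)$, with $\eps'$ in the place of $\eps$.

The path thus ends at the nearest neighbour model with spacing $q\eps$ and data $(V\circ O,h\circ O)$.

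\smallskip

Along the whole path, $\hat A$ is even, uniformly smooth, and comparable to $\eps^2+|k|^2$. In Stage 2, the above formula gives $|\partial_k^\beta\partial_s\hat A|\lesssim(\eps+|k|)^{4-|\beta|}$, and hence $|\partial_k^\beta\partial_s\hat\cC|\lesssim(\eps+|k|)^{-|\beta|}$. The heat kernel $p_t:=e^{-tA}$ is nonnegative, with $\|p_t\|_1\le1$. A dyadic decomposition in $k$ yields the standard bounds
\begin{equation}\label{kernels}
\begin{gathered}
\|\nabla p_t\|_1+\|p_t\cC\|_\infty\lesssim t^{-1/2}\quad(t\ge1),\qquad0\le\cC(x)\lesssim(1+|x|)^{-1},\\
b+\|\dot\cC\|_1\lesssim|\log\eps| .
\end{gathered}
\end{equation}

Let $\av\cdot_j$ be the Gibbs expectation, and set
\[
m_x:=\av{\phi^1_x}_j,\qquad\Psi:=\log\Big\langle\exp\sum_x\gamma_xj_x\phi_x^1\Big\rangle_0 .
\]
The following estimate is stated in continuum units, in which the magnetization is $\eps^{-1/2}m_x$ and the norms refer to $\int_\eps$.

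\begin{proposition}\label{prop:comp}
Let $K\ge1$ and $M\ge1$, and assume that
\begin{equation}\label{hyp}
|V|\le M\le K\eps^{-1},\quad V\ge-K\eps^{-1/2},\quad\mathrm{Lip}(V)\le KM\eps^{-1/2},\quad0\le h\le K\eps^{-1/2}.
\end{equation}
If $\eps$ is small enough, and the torus is large enough in terms of $\eps$, then along the whole path $\max m\lesssim\eps^{-1/2}$, and
\begin{equation}\label{comp}
|\dot\Psi|\lesssim\eps^{1/7}\Big(M\|m\|_2^2+M^{-1}\|h\|_2^2+M^{-1}\eps\|\nabla_\eps h\|_2^2\Big).
\end{equation}
If $V$ and $h$ are constant, then also $\max m\lesssim\overline{\gamma m}+h/M$.
\end{proposition}

The rest of this section is devoted to the proof, in lattice units. Set $\nu:=M\eps^2$. Then \eqref{hyp} gives
\[
\eps^2\le\nu\lesssim\eps,\qquad|v|\le2\nu,\qquad v\gtrsim-\eps^{3/2},\qquad|\nabla v|\lesssim\eps^{1/2}\nu,\qquad0\le j\lesssim\eps^2 .
\]

In the computations, we use the periodized kernels and the corresponding Wick products. This changes the coefficient of $|\phi_x|^2$ in $\cU_j$, its $s$-derivative, and the lattice sums met below, by amounts which tend to zero as the torus grows, at fixed $\eps$. By \eqref{basic} below, their effect on $\dot\Psi$ is $o(1)\|m\|_2^2$, and we omit it.

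Let $P_t$ be the Ornstein--Uhlenbeck semigroup with generator $\sum_x(\Delta_{\phi_x}-(A\phi)_x\cdot\nabla_{\phi_x})$. It acts on a Wick monomial by replacing $\phi$ with $p_t\phi$. Integration by parts gives the Schwinger--Dyson equation: for every polynomial $F$,
\begin{equation}\label{sd}
\av F_j=\av{P_TF}_j-\int_0^T\sum_y\av{\nabla_{\phi_y}\cU_j\cdot\nabla_{\phi_y}P_tF}_j\,dt .
\end{equation}
Note that
\[
\nabla_{\phi_y}\cU_j=\gamma_y\big(g\wick{|\phi_y|^2\phi_y}+(bg^2+v_y)\phi_y-j_ye_1\big)
\]
has coefficients of size $O(\eps)$. From now on, $T:=\eps^{-2/3}$ and $\vp:=p_T\phi$, so that $\eps T=T^{-1/2}=\eps^{1/3}$.

\subsection{Moment bounds}

\begin{lemma}\label{lem:mom}
For every $x$, one has $\av{|\phi_x|^2}_j\lesssim1$ and $\av{|\vp_x|^2}_j\lesssim\eps^{1/6}$.
\end{lemma}

\begin{proof}
By Ginibre's inequalities, we may take $v\equiv-c\eps^{3/2}$ and $j\equiv c\eps^2$, for a large constant $c$. The measure is then $\Gamma$-periodic. Let $\E$ be the Gaussian expectation with covariance $\cC$. The positivity of the relative entropy and Jensen's inequality give
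\[
\av{\cU_j}_j\le-\log\E e^{-\cU_j}\le\E\,\cU_j\lesssim\eps^{3/2}|\T| .
\]
Dividing by $g|\T|$, we get $\overline{\gamma\av{\wick{|\phi|^4}}_j}\lesssim\eps^{1/2}\big(1+\overline{\gamma\av{|\phi|^2}_j}\big)$. Since $\cC(0)\lesssim1$, it follows that
\begin{equation}\label{quartic}
\overline{\gamma\av{|\phi|^4}_j}\lesssim1,\qquad\overline{\gamma\av{\wick{|\phi|^4}}_j}\le C\eps^{1/2}.
\end{equation}
Integration by parts then gives
\[
\av{(\phi,A\phi)}_j=N|\T|-\sum_y\av{\phi_y\cdot\nabla_{\phi_y}\cU_j}_j\lesssim|\T| .
\]
By periodicity, $\av{|\nabla\phi_x|^2}_j\lesssim1$ at every site. Every site lies within a bounded distance of a site where $\gamma\ge1$. The first bound follows, and Lemma \ref{lem:rw} $(ii)$ extends it to all moments.

Now apply \eqref{sd} to $F=\wick{|\phi_x|^4}$. We obtain
\[
\av{\wick{|\vp_x|^4}}_j=\av{\wick{|\phi_x|^4}}_j+O(\eps T).
\]
The Wick constant of $\vp$ is $(p_{2T}\cC)(0)\lesssim\eps^{1/3}$. By \eqref{quartic}, we deduce that $\overline{\gamma\av{|\vp|^4}_j}\lesssim\eps^{1/3}$. This proves the second bound at the sites where $\gamma\ge1$. It extends to the other sites because $\av{|\nabla\vp_x|^2}_j\lesssim\|\nabla p_T\|_1^2\lesssim\eps^{2/3}$.
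\end{proof}

In particular, $m_x\lesssim1$ and $G(x,y)\lesssim1$. Set
\[
\cL(F):=\av F_j-\av F_0,\qquad\ell_x:=\cL(|\phi_x|^2),\qquad E:=\|m\|_2^2+\nu^{-2}\|j\|_2^2 .
\]
By Lemma \ref{lem:rw} $(ii)$, a positive monomial $P$ of bounded degree, with sites $x_i$, satisfies
\begin{equation}\label{basic}
0\le\cL(P)\lesssim\sum_im_{x_i}^2\quad\text{(even degree)},\qquad0\le\av P_j\lesssim\sum_im_{x_i}\quad\text{(odd degree)}.
\end{equation}
Observe also that $\|j\|_2\|m\|_2\le\nu E$.

\subsection{Local observables}

The next lemma says that, under $\cL$, a local even polynomial is equivalent to a multiple of $|\phi_x|^2$.

\begin{lemma}\label{lem:local}
Let $F_x:=\wick{\prod_{i=1}^n\phi_{x+z_{2i-1}}\cdot\phi_{x+z_{2i}}}$. Uniformly in the offsets $z_i$,
\begin{align}
\sum_x|\cL(F_x)|&\lesssim\eps^{1/6}E&&\text{if }n=2,3,\label{L1}\\
\sum_x|\cL(F_x)-\ell_x|&\lesssim\eps^{1/6}(|z_1|+|z_2|)E&&\text{if }n=1.\label{L2}
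\end{align}
Moreover, $\|\nabla m\|_2\lesssim\eps^{1/3}E^{1/2}$.
\end{lemma}

\begin{proof}
Subtract the identities \eqref{sd} for $F_x$ with and without the field. The integrand of the difference is
\[
\sum_y\cL\big(\nabla_{\phi_y}\cU_0\cdot\nabla_{\phi_y}P_tF_x\big)-\sum_y\gamma_yj_y\av{\partial_{\phi^1_y}P_tF_x}_j .
\]
The first polynomial is a linear combination of positive monomials of even degree. Its coefficients are bounded by a translation invariant family of total mass $O(\eps)$. By \eqref{basic}, the sum over $x$ of its absolute contribution is $O(\eps\|m\|_2^2)$. In the same way, the second term contributes $O(\|j\|_2\|m\|_2)$. Therefore
\begin{equation}\label{smear}
\sum_x|\cL(F_x)-\cL(P_TF_x)|\lesssim\eps TE=\eps^{1/3}E .
\end{equation}

Let $n\in\{2,3\}$. Then $P_TF_x$ is a combination of products of $k\le n$ scalar products of $\vp$, with coefficients $O(\eps^{(n-k)/3})$ by \eqref{kernels}. The terms with $k=0$ vanish under $\cL$. For the others, average Lemma \ref{lem:rw} $(ii)$ against $p_T\ge0$ in each variable. This replaces $m$ by $p_Tm$ and $G$ by $p_TGp_T$. By Lemma \ref{lem:mom}, both $(p_Tm)^2$ and $p_TGp_T$ are $O(\eps^{1/6})$. Hence $\cL$ of such a product is at most
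\[
C\eps^{(k-1)/6}\sum_i(p_Tm)^2_{x+z_i}.
\]
Summing over $x$ and using \eqref{smear} gives \eqref{L1}.

Let $n=1$ and $(z_1,z_2)\ne0$. The polynomial $\vp_{x+z_1}\cdot\vp_{x+z_2}-|\vp_x|^2$ is a combination of scalar products of $\phi$. By \eqref{kernels}, its coefficients have total mass $O\big((|z_1|+|z_2|)T^{-1/2}\big)$. So \eqref{L2} follows from \eqref{basic} and \eqref{smear}.

Finally, \eqref{sd} for $F=\phi^1_x$ and \eqref{basic} give
\[
\|m-p_Tm\|_2\lesssim T(\eps\|m\|_2+\|j\|_2)\lesssim\eps^{1/3}E^{1/2},
\]
while $\|\nabla p_Tm\|_2\lesssim\eps^{1/3}\|m\|_2$.
\end{proof}

If $V$ and $h$ are constant, then $m$ is periodic, and the last bound gives
\[
\max m\le\overline{\gamma m}+C\eps^{1/3}(\max m+j/\nu).
\]
This proves the last claim of Proposition \ref{prop:comp}. In lattice units, \eqref{comp} will follow from
\begin{equation}\label{goal}
|\dot\Psi|\lesssim\eps^{1/6}|\log\eps|\,\nu E+\|\nabla j\|_2\|m\|_2 .
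\end{equation}

We need one instance of Wick's theorem. Let $X,Y$ be linear in the field, with Gaussian covariance $\E X^aY^{a'}=c\,\delta_{aa'}$. Then the component of degree two in the Wick expansion of $\wick{|X|^2X}\cdot\wick{|Y|^2Y}$ is
\begin{equation}\label{wick2}
6(N+2)\,c^2\wick{X\cdot Y}.
\end{equation}
The other components are a constant, which $\cL$ annihilates, and Wick monomials of degree four and six, to which \eqref{L1} applies.

\subsection{Proof of \eqref{goal} in Stage 2}

We differentiate the Gaussian integral with respect to its covariance. The term $\frac12\dot\cC(0)\Delta_{\phi_x}\wick{|\phi_x|^4}$ cancels the $s$-derivative of the Wick ordering, and constants cancel in $\Psi$. This leaves
\begin{multline*}
\dot\Psi=\frac12\sum_{x,y}\dot\cC(x-y)\Big(\av{\nabla_{\phi_x}\cU_j\cdot\nabla_{\phi_y}\cU_j}_j-\av{\nabla_{\phi_x}\cU_0\cdot\nabla_{\phi_y}\cU_0}_0\Big)-\frac12\dot b\,g^2\sum_x\ell_x .
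\end{multline*}
By \eqref{kernels} and \eqref{basic}, the terms containing a factor $bg^2+v$ or $j$ contribute $O(\eps|\log\eps|^2\nu E)$. There remains the product of the two cubic terms. By \eqref{wick2}, Lemma \ref{lem:local} and the bound $|z|\,\cC(z)^2\lesssim1$, it contributes
\[
3(N+2)g^2\sum_z\dot\cC(z)\cC(z)^2\sum_x\ell_x+O\big(g^2\eps^{1/6}|\log\eps|E\big).
\]
Since $\dot b=6(N+2)\sum_z\dot\cC(z)\cC(z)^2$, the main term cancels the counterterm. As $g^2\lesssim\nu$, this proves \eqref{goal}.

\subsection{Proof of \eqref{goal} in Stage 1}

Set $F:=\frac14\sum_x\dot\gamma_x\wick{|\phi_x|^4}$. Then
\begin{equation}\label{st1}
\dot\Psi=-g\cL(F)-\frac12\dot b\,g^2\sum_x\gamma_x\ell_x-\frac12\sum_x\dot\gamma_x(bg^2+v_x)\ell_x+\sum_x\dot\gamma_xj_xm_x .
\end{equation}
If $w$ is $\Gamma$-periodic with mean zero, then $|\sum_xw_xu_x|\lesssim\|w\|_\infty\|\nabla u\|_1$ for every $u$. By \eqref{basic} and \eqref{L2}, we have $\|\ell\|_1\lesssim E$ and $\|\nabla\ell\|_1\lesssim\eps^{1/6}E$. Since $\dot\gamma$ has mean zero, Lemma \ref{lem:local} shows that the last two sums in \eqref{st1} satisfy the bound \eqref{goal}. Up to an error of the same size, we may also replace $\gamma_x$ by $1$ in the first sum.

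The term $g\cL(F)$ carries only one power of $g$. We gain another one from the oscillation of $\dot\gamma$. Letting $T\to\infty$ in \eqref{sd}, we get $\av F_j=-\sum_y\av{\nabla_{\phi_y}\cU_j\cdot Q_y}_j$, where
\begin{gather*}
Q_y=\sum_{z_1,z_2,z_3}\cK_y(z)\wick{(\phi_{y+z_1}\cdot\phi_{y+z_2})\,\phi_{y+z_3}},\\
\cK_y(z)=\int_0^\infty\sum_x\dot\gamma_x\,p_t(x-y)\prod_{i=1}^3p_t(x-y-z_i)\,dt .
\end{gather*}
Write $\dot\gamma_x=\sum_pe^{ip\cdot x}$, where $p$ runs over the $q^3-1$ nonzero points of the dual lattice of $\Gamma$, modulo $2\pi\Z^3$. The Fourier transform of $\cK_y$ is
\[
\sum_p\frac{e^{ip\cdot y}}{\hat A(k_1)+\hat A(k_2)+\hat A(k_3)+\hat A(p-k_1-k_2-k_3)} .
\]
The four momenta add up to $p\ne0$, so the denominator is bounded below. Hence $\cK_y(z)$ decays faster than any power of $|z|$, uniformly in $\eps$ and $y$.

By \eqref{basic}, the terms of $\nabla_{\phi_y}\cU_j$ other than the cubic one contribute $O(\eps|\log\eps|\nu E)$ to $g\cL(F)$. For the cubic term, \eqref{wick2} and Lemma \ref{lem:local} give
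\begin{gather*}
g\cL(F)=-g^2\sum_y\gamma_y\beta_y\ell_y+O(\eps^{1/6}\nu E),\\
\beta_y:=6(N+2)\sum_z\cK_y(z)\,\cC(z_1)\cC(z_2).
\end{gather*}
With $k_3:=p-k_1-k_2$ and $\hat A(0)=\eps^2$, Parseval's identity yields
\[
\beta_y=6(N+2)\sum_pe^{ip\cdot y}\iint\frac{\hat\cC(k_1)\hat\cC(k_2)}{\eps^2+\hat A(k_1)+\hat A(k_2)+\hat A(k_3)}\,\frac{dk_1dk_2}{(2\pi)^6}.
\]
Dropping $\eps^2$ from the denominator costs $O(\eps^2)$. After this, symmetrization in $k_1,k_2,k_3$ turns the integrand into $\frac13\hat\cC(k_1)\hat\cC(k_2)\hat\cC(k_3)$. Thus $\beta=2(N+2)\,\cC^3*\dot\gamma+O(\eps^2)$. This is a bounded periodic function, and
\[
\overline{\gamma\beta}=\tfrac12\dot b+O(\eps^2).
\]
Replacing $\gamma\beta$ by its mean as above, we see that the first two terms of \eqref{st1} cancel up to $O(\eps^{1/6}\nu E)$. This proves \eqref{goal}, and Proposition \ref{prop:comp} with it. \qed

\section{The continuum limit}\label{sec:limit}

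We now use continuum units. The periods $\Pi\subset\Z^3$ are always assumed to be compatible with the path and large in terms of $\eps$. The \emph{dyadic path} from $\eps/2$ to $\eps$ is the one with $q=2$ and $O=\mathrm{Id}$. For a model on a path, let $\bG_V$ be the operator with kernel $G(x,y)\gamma(y)$. This is the linear response of $m$ to $h$.

\subsection{Uniform bounds}

Let $\eps_M$ be the largest dyadic number below $M^{-8}$.

\begin{lemma}\label{lem:unif}
There is $M_0\ge1$ such that the following holds for $M\ge M_0$, along all the dyadic paths with spacings at most $\eps_M$.

\noindent
$(i)$ For $V\equiv M$, the row and column integrals of the kernel $\bG_M$ are $O(1/M)$.

\noindent
$(ii)$ For $V\ge-M$, one has $\bG_V(x,y)\le\mathbf K(x,y)+CM^8$, where $\mathbf K\ge0$ has row and column integrals $O(1)$.

\noindent
The same holds along the path defined by any $(q,O)$, with constants depending on $q$, if $\eps$ is small enough.
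\end{lemma}

\begin{proof}
Take $V\equiv\pm M$ and a constant $h>0$, and set $\chi:=\Psi/(h^2\,\mathrm{vol})$, where $\mathrm{vol}$ is the volume of the torus. We have $\partial_h\Psi=\mathrm{vol}\cdot\overline{\gamma m}$. The function $m$ is nondecreasing in $h$, and $m/h$ is nonincreasing by Lemma \ref{lem:rw} $(i)$. Therefore $\chi h\le\overline{\gamma m}\le2\chi h$. Under \eqref{hyp}, Proposition \ref{prop:comp} now gives
\begin{equation}\label{ric}
\max m\lesssim(\chi+M^{-1})h,\qquad|\dot\chi|\lesssim\eps^{1/7}\big(M\chi^2+M^{-1}\big).
\end{equation}
We integrate this Riccati inequality along the dyadic paths, starting from a coarse spacing $\eps_0$. The factors $\eps^{1/7}$ add up to $O(\eps_0^{1/7})$.

$(i)$ Let $V\equiv M$ and $h\le1$. We have $|a_\eps|\le c_0/\eps$ for some $c_0$. Choose a dyadic $\eps_0\in[2c_0/M,4c_0/M)$. Then \eqref{hyp} holds for $\eps\le\eps_0$, with a fixed $K$. At spacing $\eps_0$, the bare mass $M+a_{\eps_0}$ is at least $M/2$, so that $\chi\le2/M$ by Lemma \ref{lem:rw} $(i)$. If $M_0$ is large, \eqref{ric} shows that $\chi\le3/M$ at all finer spacings. Hence $\max m\lesssim h/M$, and letting $h\to0$ bounds the rows. The columns have the same average as the rows and are periodic. They thus satisfy the same bound.

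$(ii)$ Let $V\equiv-M$, $\eps_0=\eps_M$ and $h=\eps_0^{-1/2}$. At spacing $\eps_0$, Proposition \ref{prop:comp} gives $m\lesssim h$, and so $\chi\lesssim1$. Since $M\eps_0^{1/7}\le M^{-1/7}$, this bound persists at all finer spacings if $M_0$ is large. Hence $\max m\lesssim h\lesssim M^4$. Let $\mathbf K(x,y):=K_J(x,y)\gamma(y)$, with $K_J$ as in Lemma \ref{lem:rw} $(i)$. Its row integrals are $m/h\lesssim1$, and its columns are treated as before. For any $V\ge-M$, Ginibre's inequality bounds $NG(x,y)$ by $\av{\phi(x)\cdot\phi(y)}$ in this homogeneous model with a field. We conclude by Lemma \ref{lem:rw} $(i)$.

For general $(q,O)$, the path starts from a dyadic spacing, and we apply \eqref{ric} once more.
\end{proof}

Let $V$ be admissible with parameters $(M,B)$, and set $W:=M-V$, so that $0\le W\le2M\1_B$. Lemma \ref{lem:rw} $(iii)$ gives
\begin{equation}\label{res}
\bG_V\le\bG_M+\bG_MW\bG_V .
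\end{equation}
Suppose that $B\subset B(0,R)$, with $R\ge1$. By Lemma \ref{lem:unif} and Schur's test,
\begin{equation}\label{l2}
\|\bG_Vf\|_2\lesssim\|f\|_2+M^8R^{3/2}\|f\|_1 .
\end{equation}

\subsection{Removal of the cutoffs}

Let $V$ be admissible, and let $G_V^{\eps,\Pi}$ be the nearest neighbour two-point function on the torus.

\smallskip

\emph{Infinite volume.} Fix $\eps\le\eps_M$ and a finitely supported $f\ge0$. Let $L$ be the length of the shortest period, and let $\Lambda=[-R,R]^3$, with $L/8\le R\le L/4$. Turning off the bonds which leave $\Lambda$ produces the model in $\Lambda$ with zero boundary values. By \eqref{leb} and Ginibre's inequality, this decreases $G(f,f)$ by at most
\[
C(\eps)\sum_x(G_V^{\eps,\Pi}f)(x)^2,
\]
where the sum runs over the endpoints of these bonds. By \eqref{l2} and the pigeonhole principle, this is $O(1/L)$ for a suitable $R$. Consequently $G_V^{\eps,\Pi}\to G_V^\eps$ pointwise as $L\to\infty$, whatever the shape of the torus. In particular, $G^\eps_V$ satisfies the bounds of Lemma \ref{lem:unif}, as well as \eqref{res} and \eqref{l2}.

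Write $S(x-y):=G^\eps_M(x,y)$, so that $\|S\|_1\lesssim1/M$. Combining \eqref{res} with its transpose, we get
\begin{equation}\label{res2}
G_V^\eps\le S+SWS+SW\,G^\eps_V\,WS .
\end{equation}
Together with Lemma \ref{lem:unif} $(ii)$, this bounds $\|G^\eps_V\|$ uniformly in $\eps$.

\smallskip

\emph{Convergence.} Let $f\ge0$ be smooth, and assume that $B$ and the support of $f$ lie in $B(0,R)$. Integrate \eqref{comp} along a dyadic path with $h=tf$. Divide by $t^2$, let $t\to0$, and use \eqref{l2}. Then let the torus grow, and sum over the dyadic spacings. We find that $G^\eps_V(f,f)$ has a limit $G_V(f,f)$, and that
\begin{equation}\label{rate}
|G^\eps_V(f,f)-G_V(f,f)|\le C_R\,M^{17}\eps^{1/7}\|f\|_{C^1}^2,
\end{equation}
provided that $\eps\le\eps_M$ and $\mathrm{Lip}(V)\le M\eps^{-1/2}$. By polarization and the uniform bound on $\|G_V^\eps\|$, the convergence holds on $C_c(\R^3)$, and $G_V$ is a bounded nonnegative operator.

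\smallskip

\emph{Distant changes of the potential.} Let $V_1$ be admissible, let $f\ge0$, and set $u:=G^\eps_{V_1}f$. Let $S$ and $W$ refer to $V_1$. By \eqref{res}, $u\le S*(f+Wu)$. The function $f+Wu$ is supported in a fixed ball and is bounded in $L^1$, uniformly in $\eps$. By \eqref{mms} and the bound on $\|S\|_1$, we have $S(x)\lesssim|x|^{-3}$. Hence $u(x)\le C|x|^{-3}$ for $|x|\ge C$. In the setting of (P4), \eqref{lip} gives, uniformly in $\eps$,
\[
0\le G^\eps_V(f,f)-G^\eps_{V'}(f,f)\le D\int_\eps\1_{|x|\ge R}\,|x|^2u^2\le CD/R .
\]
Applying this to $V\wedge M$ and $V$ extends the convergence of $G^\eps_V$ to all traps $V$, and proves (P4).

Property (P1) follows from Ginibre's inequality and \eqref{lip}. The first bound in (P3) follows from Lemma \ref{lem:unif} $(ii)$. The second one is obtained by passing to the limit in \eqref{res2}. This is legitimate because, for smooth $f$, the functions $S*f$ are uniformly Lipschitz, and hence converge locally uniformly along a subsequence.

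\subsection{Symmetries}

By (P4), it suffices to prove (P2) for admissible $V$ and smooth $f$. Let $O$ be an orthogonal matrix with rational entries, and choose $q\ge2$ such that $qO$ has integer entries. Take $\Pi=nq^2\Z^3$, with $n$ large. Consider the following two paths:

\noindent
$\bullet$ the path defined by $(q,O)$, with data $(V,f)$ and periods $\Pi$;

\noindent
$\bullet$ the path defined by $(q,\mathrm{Id})$, with data $(V\circ O,f\circ O)$ and periods $O^{-1}\Pi\subset q\Z^3$.

\noindent
They end at the same model. As in the proof of \eqref{rate}, we deduce that for $f\ge0$,
\[
G^{\eps,\Pi}_V(f,f)-G^{\eps,O^{-1}\Pi}_{V\circ O}(f\circ O,f\circ O)=O(\eps^{1/7}).
\]
Let $n\to\infty$ and then $\eps\to0$. This proves covariance under $O$. Covariance under dyadic translations already holds on the lattice.

These maps generate a dense subgroup of the isometries of $\R^3$. By \eqref{lip} and \eqref{l2}, $G_V(f,f)$ is continuous in $V$ for the uniform norm, among admissible potentials with given parameters. Covariance under all isometries follows. Finally, reflection positivity in a coordinate plane is inherited from the lattice, and covariance transfers it to every plane. This proves (P2).

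\subsection{The diagonal of the two-point function}

\begin{lemma}\label{lem:diag}
Let $V$ be admissible with parameters $(M,B)$, and let $\eps\le\eps_M$. Then $S(0)\le C_\eps(0)+C$, and for every $x$,
\[
G^\eps_V(x,x)-S(0)\lesssim M^{1/2}+M^3G^\eps_V(\1_B,\1_B).
\]
\end{lemma}

\begin{proof}
By \eqref{gd}, $\hat S$ is bounded by the symbol of $(-\Delta_\eps)^{-1}$, which gives the first claim. Since also $\hat S\le\|S\|_1\lesssim1/M$, we have
\[
\|S\|_2^2\lesssim\int\min(M^{-2},|k|^{-4})\,dk\lesssim M^{-1/2}.
\]
Iterating \eqref{res2} once, we get
\[
G^\eps_V\le S+\sum_{i=1}^3(SW)^iS+(SW)^2\,G^\eps_V\,(WS)^2 .
\]
By Young's inequality, the kernel of $(SW)^iS$ is $O(M^{1/2})$. The kernel of $(SW)^2$ at $(x,y)$ is at most $CM^{3/2}\1_B(y)$. The second claim follows.
\end{proof}

\begin{proof}[Proof of \textup{(P5)}]
On a large cubic torus, the measure with potential $V$ has a density proportional to $e^X$ with respect to the measure with constant potential $M$, where $X=\frac12\int_\eps W|\phi|^2$. By Jensen's inequality, the relative entropy of the former with respect to the latter satisfies
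\[
\mathrm{Ent}=\av X_V-\log\av{e^X}_M\le\av X_V-\av X_M .
\]
As the torus grows, the right-hand side tends to $\frac N2\int_\eps W(x)\big(G^\eps_V(x,x)-S(0)\big)$. By Lemmas \ref{lem:diag} and \ref{lem:unif}, this is at most a constant $\mathcal E_V$ independent of $\eps$.

Restrict the $F_i$ to the lattice and orthonormalize them, which changes them by $o(1)$ in $C^2$. Set $\xi_i:=\int_\eps\nabla_\eps\phi^1\cdot F_i$. Apply \eqref{gd} to $\sqrt t\sum_i\zeta_iF_i$, and average over independent standard Gaussian variables $\zeta_i$. This gives
\[
\Big\langle\exp\Big(\frac t2\sum_i\xi_i^2\Big)\Big\rangle_M\le(1-t)^{-n/2}.
\]
By the entropy inequality,
\[
\frac t2\sum_i\av{\xi_i^2}_V\le\mathrm{Ent}+\frac n2\log\frac1{1-t}.
\]
It remains to sum by parts in $\xi_i$, to let the torus grow, and to let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of \textup{(P6)}]
Let $r=10M^{-1/2}$ and $B=B(0,2r)$. Choose an admissible $V$ with parameters $(M,B)$, equal to $-M$ on $B(0,r)$, with $\mathrm{Lip}(V)\lesssim M^{3/2}$. Let $\eps$ be the largest dyadic number below $M^{-200}$. Since $\pi^2r^{-2}<M/4$, there is a nonzero lattice function $c$, supported in $B(0,r)$, such that $\|\nabla_\eps c\|_2^2\le\frac M2\|c\|_2^2$.

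Let $\partial$ be the derivative in the direction $ce_1$, and let $\mathcal H$ be the energy \eqref{energy}. Integration by parts gives $\av{\partial^2\mathcal H}=\av{(\partial\mathcal H)^2}\ge0$. In infinite volume, this reads
\[
0\le\|\nabla_\eps c\|_2^2+\int_\eps c(x)^2\big(V(x)+a_\eps+(N+2)\la\,G^\eps_V(x,x)\big).
\]
By Lemma \ref{lem:diag} and the definition of $a_\eps$, we deduce that
\[
M\lesssim|\log\eps|+M^{1/2}+M^3G^\eps_V(\1_B,\1_B).
\]
Hence $G^\eps_V(\1_B,\1_B)\gtrsim M^{-2}$ for large $M$. Take a smooth $f$, supported in $B(0,4r)$, with $\1_B\le f\le1$ and $\|f\|_{C^1}\lesssim M^{1/2}$. By \eqref{rate},
\[
G_V(f,f)\ge G_V^\eps(\1_B,\1_B)-CM^{18}\eps^{1/7}\gtrsim M^{-2}.
\]
This completes the proof of Proposition \ref{prop:G}.
\end{proof}

\appendix

\section{Random walk estimates}\label{app}

\subsection{Proof of Lemma \ref{lem:rw}}

Consider the ferromagnet \eqref{ferro}. For a family $t=(t_x)$ of nonnegative numbers, let $\av\cdot_{J,t}$ be the ferromagnet in which $w_x$ is replaced by $w_x+2g_xt_x$. Set
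\[
z_J(t):=\Big\langle\exp\Big(-\sum_x\big(g_xt_x|\phi_x|^2+g_xt_x^2+w_xt_x\big)\Big)\Big\rangle_J .
\]
Let $\nu_{xy}$ be the positive measure on the occupation times of the walks from $x$ to $y$ generated by $A$. It is characterized by $\int e^{-w\cdot t}\nu_{xy}(dt)=(A+w)^{-1}_{xy}$ for $w\ge0$. The integration by parts formula of \cite{BFS82,BFS83a} states that
\begin{equation}\label{bfs}
\av{\phi^a_xF}_J=\sum_y\int\nu_{xy}(dt)\,z_J(t)\,\big\langle\partial_{\phi^a_y}F+\delta_{a1}J_yF\big\rangle_{J,t}.
\end{equation}

We make three observations.

\noindent
$\bullet$ One has $z_J(t+t')=z_J(t)z_{J,t}(t')$, where $z_{J,t}$ is the function $z$ of the ferromagnet $\av\cdot_{J,t}$.

\noindent
$\bullet$ By Ginibre's inequality, $\av P_{J,t}\le\av P_J$ for every positive monomial $P$.

\noindent
$\bullet$ The function $z_J(t)$ is nonincreasing in $J$. Indeed, up to a term independent of $J$, its logarithm is $-\int_0^1\sum_xg_xt_x\av{|\phi_x|^2}_{J,\tau t}\,d\tau$.

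\smallskip

$(i)$ Set $K_J(x,y):=\int z_J\,d\nu_{xy}$. Taking $F=1$ in \eqref{bfs} gives $m=K_JJ$. Taking $F=\phi^a_y$ gives $K_0=G$ and $\av{\phi^a_x\phi^a_y}_J\le K_J(x,y)+\delta_{a1}m_xm_y$. If $w\ge0$, then $z_J(t)\le e^{-w\cdot t}$, whence $K_J\le(A+w)^{-1}$.

\smallskip

$(ii)$ The lower bound is Ginibre's inequality. For the upper bounds, expand $P$ into products of components, and apply \eqref{bfs} repeatedly to the first remaining factor. Each step either pairs this factor with another one by a walk, or joins it to the field by a walk. We obtain a sum over the set $I$ of the factors joined to the field, and over pairings of $I^c$. Each term is the integral of $z_J(t_1+\dots+t_k)$ against a product of measures $\nu$, weighted by values of $J$.

Since $z_J\le z_0$, the terms with $I=\emptyset$ add up to at most $\av P_0$. In the other terms, integrate the walks one at a time, the remaining ones being frozen with total occupation time $t$. A walk from $x_i$ to the field produces $\av{\phi^1_{x_i}}_{J,t}\le m_{x_i}$. Once these walks are integrated, replace $z_J$ by $z_0$. Each remaining walk then produces $\av{\phi^1_{x_i}\phi^1_{x_{i'}}}_{0,t}\le G(x_i,x_{i'})$. The same argument with $J=0$ bounds $\av P_0$.

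\smallskip

$(iii)$ The lower bound is again Ginibre's inequality. Apply \eqref{bfs} in the ferromagnet $\av\cdot'$ associated with $w+W$ and $J=0$, to $F=\phi^1_ye^X$ with $X=\frac12\sum_uW_u|\phi_u|^2$. The derivatives
\[
\partial_{\phi^1_u}F=\delta_{uy}e^X+W_u\phi^1_u\phi^1_ye^X
\]
are series of positive monomials. We may thus bound their expectations by the values at $t=0$. Dividing by $\av{e^X}'$ gives $G\le G'+G'WG$. \qed

\subsection{The inequality \eqref{mms}}

Let $\theta$ be a lattice reflection, in a coordinate or diagonal plane, and take a symmetric volume. On one side of the plane, set $\mathsf t_x=\phi_x+\phi_{\theta x}$ and $\mathsf q_x=\phi_x-\phi_{\theta x}$. Then
\[
|\phi_x|^4+|\phi_{\theta x}|^4=\tfrac18\big(|\mathsf t_x|^2+|\mathsf q_x|^2\big)^2+\tfrac12(\mathsf t_x\cdot\mathsf q_x)^2 .
\]
For $N=2$, change the sign of the second component of $\mathsf q$. Every term of the energy which is not even in each variable is then a monomial with a negative coefficient. By the first Griffiths inequality, $\av{\mathsf q^1_x\mathsf q^1_y}\ge0$, that is, $G(x,\theta y)\le G(x,y)$. In infinite volume this yields, as in \cite{MMS},
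\[
G(0,|x|_1e_1)\le G(0,x)\le G(0,|x|_\infty e_1),
\]
together with the monotonicity of $G$ along the axes. These two facts imply \eqref{mms}.

\end{document}
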